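\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\l{\lambda}\def\o{\omega}\def\D{\Delta}\def\vt{\vartheta}
\def\cN{\mathcal N}\def\cZ{\mathcal Z}\def\cL{\mathcal L}
\def\gn{\mathfrak n}\def\gm{\mathfrak m}\def\gM{\mathfrak M}
\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}
\def\supp{\operatorname{supp}}
\def\no{\par\medskip\noindent}\def\BBox{\hfill$\blacksquare$\medskip}

\title{Weyl law for resonances of Kerr--Newman--de Sitter black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the resonances (quasinormal modes) of the massless Dirac equation, the wave
equation and the Teukolsky equations of every spin on a subextremal
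Kerr--Newman--de Sitter black hole. The rotation need not be small. We prove:
1) the Weyl law $\cN(R)\sim C_0R^3$, $0<C_0<\infty$, for the number of all resonances
in the disc of radius $R$,
2) the existence of a limiting distribution, described by elliptic integrals,
3) a forbidden domain.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Definition of the equations.}
Fix a mass $M>0$, a cosmological constant $\Lambda>0$ and real rotation and charge
parameters $a,Q$. Put $\alpha=\Lambda a^2/3$ and
\[
\D(r)=\frac{(r^2+a^2)(1-\Lambda r^2/3)-2Mr+Q^2}{1+\alpha},\qquad
\Theta(x)=\frac{(1-x^2)(1+\alpha x^2)}{1+\alpha}.
\]
The black hole is always assumed to be subextremal: $\D$ has four distinct real zeros.
The two largest, $0<r_-<r_+$, are the event horizon and the cosmological horizon.
Up to a constant factor, the metric between them is
\[
-\frac{\D}{\varrho^2}\big(d\tau-a(1-x^2)d\varphi\big)^2
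+\frac{\Theta}{\varrho^2}\big(a\,d\tau-(r^2+a^2)d\varphi\big)^2
+\varrho^2\Big(\frac{dr^2}{\D}+\frac{dx^2}{\Theta}\Big),
\]
where $\varrho^2=r^2+a^2x^2$ and $|x|\le1$. Consider a massless uncharged field of spin
$s\in\frac12\Z$ proportional to $e^{-i\o\tau+im\varphi}$, $m\in s+\Z$, and put
\[
K(r)=\o(r^2+a^2)-am,\qquad H(x)=m-a\o(1-x^2).
\]
Separation of variables (see \cite{STU}) gives two equations of the same form,
\begin{equation}\label{eq}
(D\psi')'=\Big(\frac{(G+sD'/2)^2}{D}-2sG'-\kappa D''+\nu^2\Big)\psi .
\end{equation}
The \emph{radial} equation has $(D,G,\nu)=(\D,iK,\l)$ on $(r_-,r_+)$. The
\emph{angular} equation has $(D,G,\nu)=(\Theta,-H,i\l)$ on $(-1,1)$. Here $\l^2$ is
the separation constant. We allow two choices:
\begin{itemize}
\item $\kappa=(2s^2+1)/6$, the Teukolsky equation of spin $s$;
\item $s=\kappa=0$, the wave equation.
\end{itemize}
For $s=\pm\frac12$ the functions $D^{1/4}\psi$ are the components of a solution of the
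one-dimensional Dirac system $f'=(GD^{-1}\sigma_3+\nu D^{-1/2}\sigma_1)f$, where
$\sigma_j$ are the Pauli matrices. For $Q=0$ the values $s=\pm1,\pm2$ describe
electromagnetic and gravitational perturbations.

Denote the variable in \eqref{eq} by $z$. The Wronskian
$[\psi_1,\psi_2]=D(\psi_1\psi_2'-\psi_1'\psi_2)$ does not depend on $z$.
At a zero $e$ of $D$ we have the Frobenius solutions
\[
\psi_e^\pm=D^{\pm\theta_e}\big(1+O(z-e)\big),\qquad
\theta_e=\rho_e+\frac s2,\qquad \rho_e=\frac{G(e)}{D'(e)} .
\]
The outgoing radial solutions are $\psi^-_{r_-}$ and $\psi^+_{r_+}$. Their exponents
are $\vt_\pm=\pm\theta_{r_\pm}$. The \emph{radial Jost function} $W$ and its entire
normalization $F$ are
\[
W(\o,\l,m)=[\psi^-_{r_-},\psi^+_{r_+}],\qquad
F=\frac{W}{\Gamma(1+2\vt_-)\,\Gamma(1+2\vt_+)} .
\]
The \emph{angular Jost function} $A(\o,\l,m)$ is the Wronskian of the Frobenius
solutions at $x=\pm1$ with exponents $|m\pm s|/2$. Both $F$ and $A$ are entire in
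$(\o,\l^2)$.

We have $F=0$ exactly when some nonzero solution equals $\D^{\vt_\pm}$ times a
holomorphic function near both points $r_\pm$. This is the condition of regularity
across the future horizons. (If $\psi/\Gamma(1+2\vt)$ vanishes identically, then
$2\vt$ is a negative integer, no logarithm occurs, and every solution has the required
form at that end.)

\no{\bf Definition.} {\it A triple $(\o,\l^2,m)$, $m\in s+\Z$, is a {\bf resonance} if
$F=A=0$. Its multiplicity is the intersection multiplicity of the curves $F=0$ and
$A=0$ in the $(\o,\l^2)$-plane.}

\medskip
Frequencies are measured by a Killing field $\partial_\tau+\Omega\partial_\varphi$,
$\Omega\in\R$. Thus the frequency of a resonance is $\sigma=\o-\Omega m$.

\no{\bf Condition A.} {\it This field is timelike on some sphere $r=r_0\in(r_-,r_+)$,
that is,}
\[
\D(r_0)\big(1-a\Omega(1-x^2)\big)^2>\Theta(x)\big(\Omega(r_0^2+a^2)-a\big)^2,
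\qquad |x|\le1 .
\]
For every subextremal black hole and every $r_0$, this holds with
$\Omega=a/(r_0^2+a^2)$; these frames were used in \cite{PV}. It holds with $\Omega=0$
whenever $\max_{[r_-,r_+]}\D>a^2\max_{[-1,1]}\Theta$, in particular for zero or slow
rotation.

Let $\cN(R)$ be the number of resonances with $|\sigma|\le R$, counted with
multiplicity, and let $\cN_m(R)$ be the number of those with a given $m$.
Our main result is the Weyl law.

\begin{theorem}\label{T1}
Let Condition A hold. Then there is $C_0\in(0,\infty)$ such that
\[
\cN(R)=C_0R^3(1+o(1))\qquad\text{as }R\to\infty .
\]
Moreover, the measures $R^{-3}\sum\delta_{\sigma/R}$, summed over all resonances,
converge weakly to a measure $\gM$ on $\{\Im\sigma\le0\}$ that is homogeneous of
degree $3$.
\end{theorem}

\noindent{\bf Remark.} The number of resonances with $|\sigma|\le R$ in a sector is
therefore $cR^3+o(R^3)$, provided its sides avoid a countable set of directions.

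\medskip
Next we give the forbidden domain and a bound that is uniform in $m$.

\begin{theorem}\label{T2}
Let Condition A hold. There is a constant $C$ such that

i) every resonance satisfies $|m|+|\l|\le C(1+|\sigma|)$;

ii) $\cN_m(R)\le CR^2$ for all $m$ and all $R\ge1$.
\end{theorem}

To describe $\gM$ we rescale. For $t\ge1$ put
\begin{equation}\label{scaled}
\begin{aligned}
F_t(\o,\l)&=(t^{2\vt_-+2\vt_+}F)(t\o,t\l,m),& u_t&=t^{-1}\log|F_t|,\\
A_t(\o,\l)&=A(t\o,t\l,m),& v_t&=t^{-1}\log|A_t| .
\end{aligned}
\end{equation}
Apart from finitely many values, $s+\Z$ is the union of four progressions of step $2$.
Two of them tend to $+\infty$ and two to $-\infty$. Denote their signs by
$\mu_1,\dots,\mu_4$. Let $\pi_*$ denote the push-forward under $(\o,\l)\mapsto\o$, and
let $dd^c=\frac i\pi\partial\bar\partial$.

\begin{theorem}\label{T3}
Let $t=|m|\to\infty$ along the $j$-th progression. Then $u_t\to u$ and $v_t\to v$ in
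$L^1_{loc}(\C^2)$, where $u,v$ are plurisubharmonic and $u$ is locally bounded.
The resonances with azimuthal number $m$ satisfy, in the sense of weak convergence,
\[
\frac1{m^2}\sum\delta_{\o/|m|}\ \longrightarrow\ \gm_j:=\frac12\,\pi_*(dd^cu\wedge dd^cv).
\]
Under Condition A the constant in Theorem \ref{T1} is
\begin{equation}\label{C0}
C_0=\frac16\sum_{j=1}^4\int\frac{d\gm_j(\o)}{|\o-\Omega\mu_j|^3}.
\end{equation}
\end{theorem}

\noindent{\bf Remarks.} 1) Near almost every point, each of $u,v$ is the maximum of the
real parts of finitely many elliptic integrals and elementary functions
(Section \ref{s-exp}). We do not evaluate \eqref{C0} in closed form.

2) Resonances and multiplicities are defined here by the separated equations. We do not
compare these multiplicities with ranks of residues of a resolvent. The case
$\Lambda=0$ is not treated.

\no{\bf General comments.}
For compactly supported potentials in one dimension, the asymptotics of the counting
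function is due to Zworski \cite{Z87} for Schr\"odinger operators, and to Iantchenko
and Korotyaev \cite{IK14,IK15} for massive and radial Dirac operators. The proofs in
\cite{IK14,IK15} apply Levinson's theorem to a single entire function. In three
dimensions the angular momentum grows together with the frequency, and much more
information is needed. For radial potentials this was done in \cite{Z89}.

Radial Dirac and Schr\"odinger operators with exponentially decaying potentials arise
from black holes. Their resonances near the real axis are well understood. They form a
lattice, by S\'a Barreto and Zworski \cite{SZ} for Schwarzschild(--de Sitter), by
Dyatlov \cite{D12} for slowly rotating Kerr--de Sitter, and by Iantchenko
\cite{I17,I18} for Dirac fields. Their number in a band is of order $R^2$, see
\cite{DZ}.

A Weyl law of order $R^3$ for \emph{all} resonances of a black hole was conjectured by
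Jaramillo, Macedo, Meneses-Rojas, Raffaelli and Al Sheikh \cite{JM}. For waves on
Schwarzschild--de Sitter, J\'ez\'equel \cite{J} proved the upper bound $O(R^3)$, and
Hitrik and Zworski \cite{HZ} proved a lower bound $cR^3$. To our knowledge, the
asymptotics was not known for any of the black holes considered here, and neither cubic
bound was known when $a\ne0$. Theorem \ref{T1} establishes the conjectured power law.
We make no claim about the geometric form of the constant proposed in \cite{JM}.

We use the complex WKB method \cite{F,V}, in the form based on triangulations due to
Gaiotto, Moore and Neitzke \cite{GMN}. Elliptic periods were related to quasinormal
modes in \cite{AGH}. Counting common zeros of exponential sums by a Monge--Amp\`ere
measure goes back to Kazarnovskii \cite{Ka}.

Rotation causes a specific difficulty. The angular problem is then non-selfadjoint and
depends on $\o$, so we must count common zeros of two functions. Convergence of $u_t$
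and $v_t$ does not determine this number. We show that the two zero sets are transversal
almost everywhere, which gives a lower bound. The remaining defect is a nonnegative
superharmonic function. It vanishes for $\Im\o>0$, and hence everywhere.

\no{\bf The plan of the paper.} Section \ref{s-psh} contains the function theory.
Section \ref{s-jost} estimates the Frobenius solutions, and Section \ref{s-forb}
finds the forbidden domain. In Section \ref{s-exp} we show that the Jost functions are
locally exponential sums. Sections \ref{s-count} and \ref{s-low} complete the proofs.
The Appendix proves the independence of radial and angular periods.

\no{\bf Notations.} We write $p=(\o,\l,m)$. The functions $G,\nu,\rho_e$ are linear
in $p$. Put
\[
P=G^2+\nu^2D,\qquad \eta=\frac{\sqrt P}{D}\,dz,\qquad q=\frac{H}{\sqrt\Theta}.
\]
So $P=\l^2\D-K^2$ in the radial case and $P=H^2-\l^2\Theta$ in the angular case. Let
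\[
c_1=\max_{|x|<1}\frac{|a|(1-x^2)}{\sqrt\Theta}=|a|\sqrt{1+\alpha},\qquad
c_2=\min_{r_-<r<r_+}\frac{r^2+a^2}{\sqrt\D}.
\]
The function $(1+\alpha)\D-r^2$ decreases for $r>0$ and is negative at $r_-$. Hence
$c_1<c_2$. The letters $c,C$ denote positive constants independent of $t$.

\section{Plurisubharmonic functions and exponential sums}\label{s-psh}

We recall three facts, see \cite[Theorem 4.1.9]{H} and \cite[Chapters I, III]{De}.

(P1) Let plurisubharmonic (psh) functions $u_t$ be locally uniformly bounded above, and
bounded below at one point. Then a subsequence converges in $L^1_{loc}$ to a psh
function $u$. If $\tilde u>u$ is continuous, then eventually $u_t\le\tilde u$ on each
compact set. The convergence is locally uniform where the $u_t$ are pluriharmonic.

(P2) For holomorphic $f$, the current of integration $[f=0]$ equals $dd^c\log|f|$.
If $T$ is a closed positive $(1,1)$-current in $\C^2$ and $u$ is psh and locally
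bounded, then $dd^cu\wedge T:=dd^c(uT)$ is a positive measure. The same formula with
$u=\log|f|$ and $T=[g=0]$ counts the common zeros of $f,g$ with multiplicity, if they
are isolated. We write $\|T\|$ for the trace measure.

(P3) (Siu) The restriction of $T$ to an irreducible curve $Z$ is $c[Z]$, where $c\ge0$
is the infimum of the Lelong numbers of $T$ on $Z$.

\begin{lemma}\label{L-mass}
Let $u$ be a bounded psh function. If $T$ has no mass on a curve $Z=\{f=0\}$, then
neither has $dd^cu\wedge T$.
\end{lemma}

\noindent{\bf Proof.} The functions $w_k=(|f|^2+e^{-k^2})^{1/k}$ are smooth, psh and
locally uniformly bounded. They tend to $1$ off $Z$ and to $0$ on $Z$. So $w_kT\to T$
and $w_k^2T\to T$. Hence the positive measures $dd^cw_k\wedge T$ and
$2\,dw_k\wedge d^cw_k\wedge T\le dd^c(w_k^2)\wedge T$ tend to zero. For a test function
$\phi$, the Cauchy--Schwarz inequality gives
\[
\int\phi(1-w_k)\,dd^cu\wedge T=\int uT\wedge dd^c\big(\phi(1-w_k)\big)\to0 .
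\]
The left side tends to $\int_Z\phi\,dd^cu\wedge T$. \BBox

We use Ax's theorem \cite{Ax} in the following form. If holomorphic germs
$\ell_1,\dots,\ell_n$ of one variable are linearly independent over $\mathbb Q$ modulo
constants, then the field $\C(\ell_1,\dots,\ell_n,e^{\ell_1},\dots,e^{\ell_n})$ has
transcendence degree at least $n+1$ over $\C$.

\begin{lemma}\label{L-ax}
Let $f=\sum a_ie^{\alpha_i(w)}$ and $g=\sum b_je^{\beta_j(w)}$ be finite sums with
nonzero coefficients, where the $\alpha_i$, and likewise the $\beta_j$, are distinct
linear forms on $\C^2$. Suppose that
$(\alpha_i-\alpha_{i'})\wedge(\beta_j-\beta_{j'})\ne0$ for all $i\ne i'$, $j\ne j'$.
Then the common zeros of $f$ and $g$ are isolated.
\end{lemma}

\noindent{\bf Proof.} Suppose that $f=g=0$ on an irreducible curve. If it is a line,
then some $\alpha_i-\alpha_{i'}$ and some $\beta_j-\beta_{j'}$ both annihilate its
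direction, which is excluded.

Otherwise no nonzero linear form is constant on the curve. Let $\ell_1,\dots,\ell_n$ be
a basis of the additive group generated by all $\alpha_i,\beta_j$. The $\ell_k$
generate a field of transcendence degree at most $2$. By Ax's theorem, the functions
$e^{\ell_k}$ on the curve generate a field of transcendence degree at least $n-1$. So
the prime ideal of Laurent relations among them has height one and is principal. Its
generator is not a monomial, and it divides $f$ and $g$, regarded as Laurent
polynomials. Its Newton polytope is a Minkowski summand of the polytopes of $f$ and
$g$, so these have parallel edges. This is excluded as well. \BBox

We say that holomorphic functions $f_t$ have an \emph{expansion} near a point if,
uniformly in a neighbourhood of it,
\begin{equation}\label{expansion}
f_t=t^N\sum_{i=1}^n\big(b_i+o(1)\big)e^{tZ_i},\qquad t\to\infty .
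\end{equation}
Here $N$ is real, $b_i$ and $Z_i$ are holomorphic, $b_i$ has no zeros, and
$Z_i-Z_{i'}$ is nonconstant for $i\ne i'$. Then $t^{-1}\log|f_t|\to\max_i\Re Z_i$
almost everywhere in this neighbourhood.

\begin{lemma}\label{L-trans}
Let $F_t,A_t$ have isolated common zeros, and expansions near $\zeta_0\in\C^2$ with
exponents $Z_i$ and $Y_j$. Suppose that for $i\ne i'$, $j\ne j'$ the forms
$d(Z_i-Z_{i'})$, $d(Y_j-Y_{j'})$ and their wedge product are nonzero at $\zeta_0$.
Put $u_t=t^{-1}\log|F_t|$, $v_t=t^{-1}\log|A_t|$, $u=\max\Re Z_i$, $v=\max\Re Y_j$.
Then $dd^cu_t\wedge dd^cv_t\to dd^cu\wedge dd^cv$ near $\zeta_0$.
\end{lemma}

\noindent{\bf Proof.} For $\zeta$ in a small closed ball about $\zeta_0$ put
$f(w)=t^{-N}e^{-tu(\zeta)}F_t(\zeta+w/t)$, and define $g$ from $A_t$ in the same way.
Every sequence of pairs $(f,g)$ with $t\to\infty$ has a subsequence converging locally
uniformly to a pair as in Lemma \ref{L-ax}. We claim that for large $t$
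\begin{equation}\label{cln}
\int_{|w|<1}\big|\log|f|\big|\,d\|[g=0]\|\le C\,\|[g=0]\|\big(\{|w|<2\}\big).
\end{equation}
If the left side is nonzero, then $g$ vanishes somewhere in the unit ball, and the mass
on the right is at least $c$ by Lelong's inequality. So it suffices to bound the left
side along a convergent subsequence.

Cover the closed unit ball by the interiors of finitely many spherical shells, that is,
by the balls they enclose, chosen so that the shells contain no common zeros of the
limit pair. For each shell use the identity
\[
\int\phi\,dd^c\log|f|\wedge[g=0]=\int\log|f|\,dd^c\phi\wedge[g=0],
\]
where $\phi$ vanishes outside the shell and the enclosed ball. The contribution of the
shell to the right side is bounded. Taking $\phi=1$ on the enclosed ball, we see that
the number of common zeros there is bounded. Taking $\phi=|w|^2$ on the enclosed ball,
we then see that the integral of $\log|f|$ over it with respect to $\|[g=0]\|$ is
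bounded. Since $\log|f|\le C$, this proves \eqref{cln}.

Let $T_t=dd^cv_t$; its mass is locally bounded. Integrate \eqref{cln} in $\zeta$ and
use that $u$ is Lipschitz. This gives $\int|u_t-u|\,d\|T_t\|=O(t^{-1}\log t)$ near
$\zeta_0$. Hence $u_tT_t\to u\,dd^cv$, and we apply $dd^c$. \BBox

\section{Estimates of the Frobenius solutions}\label{s-jost}

Consider \eqref{eq} with the parameter $tp$, where $p$ is bounded and $t\ge1$. The
vector $\Psi=(\psi,D\psi'/t)$ satisfies
\begin{equation}\label{sys}
D\Psi'=t\begin{pmatrix}0&1\\P_t&0\end{pmatrix}\Psi .
\end{equation}
Here $P_t$ is a polynomial in $z,p,1/t$ that reduces to $P$ at $1/t=0$. Put
\[
\widetilde W=W\sin(2\pi\vt_-)\sin(2\pi\vt_+).
\]
This is an entire function of $p\in\C^3$.

\begin{lemma}\label{L-up}
Let $\psi$ be a Frobenius solution whose exponent $\vt$ satisfies $|k+2\vt|\ge\frac14$
for all integers $k\ge1$. Then $e^{-Ct}\le\|\Psi\|\le e^{Ct}$ on compact subsets of the
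radial or angular interval. Moreover, $|\widetilde W(tp)|\le e^{Ct}$ for all bounded
$p$, and $u_t,v_t$ are locally uniformly bounded above when $m/t$ is bounded.
\end{lemma}

\noindent{\bf Proof.} Write $\psi=D^\vt f$, $f=\sum f_nw^n$, $w=z-e$, $f_0=1$. Then
\[
wf''+(1+2\vt)f'=wB_1f'+B_0f,
\]
where $B_1=O(t)$ and $B_0=O(t^2)$ are holomorphic in a fixed disc $|w|<2\varepsilon$.
Cauchy's estimates give
\[
n|n+2\vt|\,|f_n|\varepsilon^n\le Ct(n+t)\sum_{k<n}|f_k|\varepsilon^k .
\]
Hence
\[
|f_n|\varepsilon^n\le\prod_{k\le n}\Big(1+\frac{Ct}{|k+2\vt|}\Big)\Big(1+\frac tk\Big)
\le\prod_{k\le n}\Big(1+\frac{C't}{k}\Big)^2\le4^{n+C't+1},
\]
because the $k$-th smallest of the numbers $|k+2\vt|$ is at least $ck$. So
$\|\Psi\|\le e^{Ct}$ on a small fixed circle. By the maximum principle, $|f|\ge1$
somewhere on that circle. Gronwall's inequality for \eqref{sys} gives both bounds.

In the radial case, $\sin(2\pi\vt)\Psi$ and $t^{2\vt}\Psi/\Gamma(1+2\vt)$ are entire in
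$\o$, and the two scalar factors are $O(e^{Ct})$. The excluded values of $\o$ form
disjoint discs, and the maximum principle extends the upper bound into them. \BBox

A piecewise smooth path $z(y)$, $y\in\R$, in $\C\setminus\{D=0\}$ is \emph{progressive}
for $p$ if the following holds. It converges exponentially to zeros $e,e'$ of $D$ as
$y\to\mp\infty$, the polynomial $P$ has no zeros on its closure, and for a continuous
branch of the root
\[
\Re\big(\sqrt P\,\dot z/D\big)\ge c,\qquad |\dot z/D|\le C .
\]
Such a path remains progressive for all nearby $p$. At each end exactly one of the
numbers $\rho=\pm\rho_e$ makes $D^\rho$ decay along the path. This $\rho$ does not lie
in $(-\infty,0]$, so the corresponding Frobenius solution is defined for large $t$.
We call it \emph{recessive}.

\begin{lemma}\label{L-wkb}
Let $\gamma$ be progressive for $p_0$. Let $\psi_1,\psi_2$ be the recessive solutions
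at its two ends, continued along $\gamma$, and let $\rho,\rho'$ be the corresponding
numbers. Then, uniformly for $p$ near $p_0$,
\[
[\psi_1,\psi_2]=t\big(b(p)+o(1)\big)e^{tI_\gamma(p)},
\]
where $b$ is holomorphic and nonzero, and
\[
I_\gamma=\lim_{z\to e,\ z'\to e'}\Big(\int_z^{z'}\eta+\rho\log D(z)+\rho'\log D(z')\Big).
\]
\end{lemma}

\noindent{\bf Proof.} Put
$\Psi=P_t^{-1/4}\left(\begin{smallmatrix}1&1\\ \sqrt{P_t}&-\sqrt{P_t}\end{smallmatrix}\right)\Phi$.
Then
\[
\dot\Phi=\Big(tk\sigma_3+\frac{\dot P_t}{4P_t}\sigma_1\Big)\Phi,\qquad
k=\sqrt{P_t}\,\dot z/D,\qquad \Re k\ge c/2 .
\]
The function $\dot P_t/P_t$ is bounded and integrable, uniformly in $t,p$. Volterra
iteration gives solutions $e^{t\int k}\big((1,0)+O(1/t)\big)$ and
$e^{-t\int k}\big((0,1)+O(1/t)\big)$, with errors uniform in $y$. They span the
solutions that decay at $-\infty$ and at $+\infty$ respectively. After normalization
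we get
\[
[\psi_1,\psi_2]=-2t\big(P_t(e)P_t(e')\big)^{1/4}(1+o(1))e^{tI_t},
\]
where $I_t$ is defined like $I_\gamma$, with $P_t$ in place of $P$ and the exponents
divided by $t$ in place of $\rho,\rho'$. Since $I_t$ is holomorphic in $(p,1/t)$, the
lemma follows. \BBox

\section{The forbidden domain}\label{s-forb}

Let $t_k\to\infty$, $p_k\to p$, and let $\psi_k\ne0$ solve \eqref{eq} with the
parameter $t_kp_k$. By \eqref{sys}, the functions $t_k^{-1}\log\|\Psi_k\|$ are locally
uniformly Lipschitz on the universal cover of $\C\setminus\{D=0\}$. After adding
constants and passing to a subsequence, they converge locally uniformly to a function
$\phi$.

Near a point where $P\ne0$ there is a Liouville--Green basis of solutions
$e^{\pm t\int\sqrt{P_t}dz/D}\big((1,\pm\sqrt P)+o(1)\big)P^{-1/4}$, see \cite{F}.
Therefore, locally,
\begin{equation}\label{convex}
\phi=\max(k_++\xi,\ k_--\xi),\qquad \xi=\Re\int\eta,\qquad k_\pm\in[-\infty,\infty).
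\end{equation}
Thus $\phi$ is locally a convex function of $\xi$ with slopes $\pm1$.

\begin{lemma}\label{L-mono}
Let $e$ be an endpoint of the radial or angular interval. Suppose that near $e$ the
solution $\psi_k$ is $D^{\vt_k}$ times a holomorphic function, where
$\vt_k/t_k\to\rho=\pm\rho_e$. Let $J$ be an open subinterval on which
$P\notin(-\infty,0]$. Then $\phi$ is strictly increasing on $J$, in the direction away
from $e$, in each of the following cases:

a) $e\in\partial J$ and $\Re\rho>0$;

b) $e\in\partial J$, $\rho=0$ and $P'(e)\ne0$;

c) $P$ is real, $\rho\in i\R\setminus\{0\}$, the endpoint $z_1$ of $J$ nearer to $e$ is
a simple zero of $P$, and $P<0$ between $e$ and $z_1$.
\end{lemma}

\noindent{\bf Proof.} The function $\xi$ is strictly monotone on $J$. By convexity, it
suffices to show that $\phi$ does not decrease on an initial part of $J$.

a) The maximum principle for $D^{-\vt_k}\Psi_k$ gives $\phi\le\Re(\rho\log D)+C$. So
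$\phi\to-\infty$ as $z\to e$ in $J$.

For b) and c), measure $\xi$ from the zero of $P$, namely $e$ or $z_1$. The lines
$\xi=0$ cut a neighbourhood of $z_1$ into three sectors, and a neighbourhood of $e$ into
one sector that is adjacent to itself. The map $\int\eta$ takes each sector onto a
half-disc. By \eqref{convex}, in each sector we have $\phi=\mathrm{const}\pm|\xi|$ near
the vertex. Convexity across the lines $\xi=0$ forbids the minus sign in two adjacent
sectors.

b) Since $\rho=0$, the function $\phi$ is single-valued near $e$. So the sign is plus.

c) Choose the branch of $\eta$ with residue $\rho$. On a small circle about $e$ the
function $\xi$ is strictly monotone. After one turn, $\phi$ and $\xi$ both change by
$\Re(2\pi i\rho)$. Since $|d\phi|\le|d\xi|$, we get $d\phi=d\xi$ on the circle. So
$\phi-\xi$ is constant near one point of the segment between $e$ and $z_1$. This
segment is a level line of $\xi$, so by \eqref{convex} the same is true near all its
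points. Hence one of the two sectors adjacent to the segment has the minus sign. The
third sector, which contains the initial part of $J$, then has the plus sign. \BBox

We need one fact about the radial polynomial:
\begin{equation}\label{two}
\text{for real $p$ with $\l\ne0$, $P$ has at most two zeros in $[r_-,r_+]$,}
\end{equation}
counted with multiplicity. Indeed, $P$ is a quartic with negative leading coefficient
and no cubic term. If three zeros lie in $[r_-,r_+]$, the fourth is negative, and $P>0$
between it and the least positive zero. As $P(r_-)=-K(r_-)^2\le0$, that zero is $r_-$,
and $P'(r_-)\le0$. But then $K(r_-)=0$, so $P'(r_-)=\l^2\D'(r_-)>0$.

Let $\cZ_F\subset\C^2\times\R$ be the set of limits of $p_k$, where $t_k\to\infty$,
$F(t_kp_k)=0$, and the last coordinate of $t_kp_k$ lies in $s+\Z$. Define $\cZ_A$ in the
same way. Both sets are closed cones. We write their points as $(\o,\l,\mu)$.

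\begin{proposition}\label{P-cone}
i) If $(\o,\l,\mu)\in\cZ_A$ and $(\l,\mu)\ne0$, then $\l^2-q(x)^2\ge0$ for some
$x\in(-1,1)$. On all of $\cZ_A$ we have $|\Im\l|\le c_1|\Im\o|$.

ii) On $\cZ_F\cap\{\Im\o>0\}$ we have $|\Im\l|\ge c_2\Im\o$.

iii) $\cZ_F$ contains no real point for which $\l^2\D>K^2$ somewhere in $(r_-,r_+)$.

iv) If $t\to\infty$ and $m/t\to\mu$, then $u_t(i,0)\ge-C$ and $v_t(0,i)\ge-C$.
\end{proposition}

\noindent{\bf Proof.} At a zero of $F$ or $A$, a single solution has the prescribed form
at both ends. So Lemma \ref{L-mono} cannot apply to both ends with the same $J$. Note
also that if $z_1^2=z_2^2+k^2$ with real $k$, then $|\Im z_1|\le|\Im z_2|$, because
$z_1$ is an eigenvalue of $z_2\sigma_3+k\sigma_1$.

i) Here $\rho=|\mu|/2$ at both ends, so a) or b) applies unless $P\le0$ at some $x$. The
second assertion follows from $|\Im q|\le c_1|\Im\o|$.

ii) Here $\Re\rho>0$ at both ends. So $K^2/\D-\l^2\ge0$ at some $r$, and
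$|\Im\l|\ge\Im K/\sqrt\D$ there.

iii) By \eqref{two}, the set $J=\{P>0\}\cap(r_-,r_+)$ is an interval whose endpoints are
simple zeros of $P$. At each end b) or c) applies.

iv) At these points Lemma \ref{L-mono} applies to both Frobenius solutions, with $J$ the
whole interval. So at its midpoint the two vectors $\Psi$ are asymptotically parallel to
different vectors $(1,\pm\sqrt P)$. Now use the lower bound of Lemma \ref{L-up} and
Stirling's formula. \BBox

\noindent{\bf Proof of Theorem \ref{T2} i).} If the bound fails, then
$\cZ_F\cap\cZ_A$ contains a point $(\Omega\mu,\l,\mu)\ne0$. By Proposition
\ref{P-cone} i), $\l$ is real and $\l^2\ge q(x)^2$ for some $x$. If $\mu\ne0$,
Condition A says that $q(x)^2>K(r_0)^2/\D(r_0)$. If $\mu=0$, then $K=0$ and $\l\ne0$.
Both cases contradict Proposition \ref{P-cone} iii). \BBox

Since some $\Omega$ always satisfies Condition A, we have $|\l|\le C(1+|\o|+|m|)$ for
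all resonances. It follows that \emph{for each $m$ the resonances are isolated}. Indeed,
a common component of $F=0$ and $A=0$ would project properly, hence onto, the
$\o$-plane. It would then contain points with $\o=it$, $t\to\infty$, and $\l=O(t)$.
This contradicts Proposition \ref{P-cone} i), ii), because $c_1<c_2$.

We also record the classical eigenvalue asymptotics. Let $\o$ be real, $t=|m|$ and
$\mu=m/t$. The zeros of $A_t(\o,\cdot)$ are the square roots of the simple eigenvalues
of a selfadjoint Sturm--Liouville operator
\[
-t^{-2}\partial_x\Theta\partial_x+q^2+O(t^{-1})(1+q^2).
\]
Here $q$ is taken at $(\o,\mu)$, and $q^2\ge c/\Theta$ near $x=\pm1$. By
Dirichlet--Neumann bracketing, for $\l\ge0$ the number of eigenvalues not exceeding
$\l^2$ is
\begin{equation}\label{weyl}
\frac t\pi\int_{-1}^1\sqrt{(\l^2-q^2)_+}\,\frac{dx}{\sqrt\Theta}+o(t).
\end{equation}

\section{The Jost functions as exponential sums}\label{s-exp}

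In this section $t=|m|\to\infty$ along one of the four progressions, and
$\mu=m/t=\pm1$. In the angular case we first assume $a\ne0$, so that $D$ is a quartic.

Call $p$ \emph{regular} if $P$ has four distinct zeros and $G(e)\ne0$ at each zero $e$
of $D$ for which $G(e)$ is not identically zero in $p$. The exception occurs only in
the radial case with $a=Q=0$ and $e=0$. At a regular point $\l\ne0$.

Let $\Sigma_p$ be the compact elliptic curve $w^2=P(z)$. A \emph{period} is a germ of a
function of $p$ of the form
\[
Z=k\oint_\Gamma\eta+\ell(\o,m),
\]
where $k\ne0$ is a constant, $\ell$ is linear, and $\Gamma$ is not homologous to zero on
$\Sigma_p$. Moving $\Gamma$ across a pole of $\eta$ changes only $\ell$. So a period
continues analytically, as a period, along every path on which $P$ keeps four distinct
zeros. It is homogeneous of degree one, and
\begin{equation}\label{dl}
\partial_\l Z=\pm k\l\oint_\Gamma\frac{dz}{\sqrt P}\ne0 .
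\end{equation}

Let $\cL$ be the union of the following vertical lines in the $\o$-plane, taken at
$m=\mu$: the lines $\Re K(r_\pm)=0$ and, if $a\ne0$, the line $\Re H(i/\sqrt\alpha)=0$.

\begin{proposition}\label{P-exp}
Let $\o\notin\cL$.

i) If $(\o,\l,\mu)$ is regular for the radial equation, then $F_t$ has an expansion near
$(\o,\l)$. Each difference of its exponents is a radial period or a nonconstant affine
function of $\o$.

ii) If $a\ne0$ and $(\o,\l,\mu)$ is regular for the angular equation, then $A_t$ has an
expansion near $(\o,\l)$, and each difference of its exponents is an angular period.
If $a=0$, it has an expansion for $\l\ne0,\pm1$, with differences
$\pm2\pi i\l+\mathrm{const}$.

Consequently $u_t\to u$ and $v_t\to v$ in $L^1_{loc}(\C^2)$. The function $u$ is locally
bounded.
\end{proposition}

\noindent{\bf Proof.} {\it Step 1. The point $z=\infty$.} Solutions of \eqref{eq} have
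no monodromy around $\infty$. In the Teukolsky case, $f=\sqrt D\,\psi$ satisfies
\[
D^2f''=\Big(P+s(GD'-2G'D)+\frac{s^2-1}{12}(3D'^2-4DD'')\Big)f .
\]
The bracket has degree at most $4$, so $\infty$ is an ordinary point. For the wave
equation the solutions behave like $1$ and $z^{-3}$. No logarithm occurs, because $D$
has no cubic term and $G$ has no linear term. Thus solutions are single-valued on the
universal cover $\widetilde X$ of the sphere punctured at the zeros of $D$.

{\it Step 2. Strips.} Fix a regular point $p_0$. The quadratic differential $\eta^2$ has
simple zeros and is regular at $\infty$. It has double poles at the zeros $e$ of $D$,
except for a simple pole if $G(e)=0$. Call the zeros and the simple pole
\emph{critical points}. Consider the trajectories
$\Im(e^{-i\beta}\int\eta)=\mathrm{const}$. For all but countably many
$\beta\in(-\frac\pi2,\frac\pi2)$, no trajectory has critical points at both ends, and
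$\Re(e^{-i\beta}\rho_e)\ne0$ at all double poles. Fix such a $\beta$.

We use the horizontal strip decomposition \cite[\S\S3.4, 3.5 and Lemma 3.1]{BS}. Three
trajectories leave each zero, one leaves the simple pole, and all of them end at double
poles. They cut the sphere into finitely many strips $S$. Each strip is swept out by
trajectories joining two double poles, possibly equal, and has one critical point on
each of its two sides.

In each strip fix a trajectory $\gamma_S$ that avoids $\infty$. It is progressive. The
recessive solution at $e$ is selected by $\Re(e^{-i\beta}\rho)>0$, so it is the same for
all strips ending at $e$. Let $X_S$ be the Wronskian of Lemma \ref{L-wkb} for
$\gamma_S$. Thus, uniformly near $p_0$,
\begin{equation}\label{XS}
X_S=t(b_S+o(1))e^{tI_S}.
\end{equation}

{\it Step 3. An exact formula.} A \emph{cusp} is a component of the preimage in
$\widetilde X$ of a small punctured disc about a double pole $e$. Each cusp $\mathsf c$
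carries a recessive solution $f_{\mathsf c}$, defined up to a power of
$\varkappa_e=e^{2\pi i\theta_e}$. If a lift of $S$ joins $\mathsf c$ to $\mathsf c'$,
then $[f_{\mathsf c},f_{\mathsf c'}]$ is $\pm X_S$ times a monomial in the
$\varkappa_e$.

Introduce a grading with one generator $\mathbf 1_e$ for each double pole. Give
$f_{\mathsf c}$ the degree $\mathbf 1_e$, give $X_S$ the degree
$\mathbf 1_e+\mathbf 1_{e'}$, where $e,e'$ are the ends of $S$, and give $\varkappa_e$
degree $0$. The three lifted strips around a zero join three cusps in pairs, and
\[
[f_1,f_2]f_3+[f_2,f_3]f_1+[f_3,f_1]f_2=0 .
\]
Two lifted strips adjacent at the simple pole join cusps $\mathsf c,g\mathsf c$ and
$g\mathsf c,g^2\mathsf c$, where $g$ is the monodromy about that pole. Its exponents are
$\pm s/2$, so $g^2=2\cos(\pi s)g-1$ on solutions.

Any two lifted strips are connected by a finite chain of adjacent ones. By induction
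along the chain, the Wronskian of \emph{any} two solutions $f_{\mathsf c}$ is a
homogeneous Laurent polynomial in the $X_S$ and $\varkappa_e$. Its coefficients do not
depend on $t$ or $p$.

This applies to $A$, since the solutions with exponents $|m\pm s|/2$ are the recessive
ones. An outgoing radial solution may instead be the other Frobenius solution
$f^*_{\mathsf c}$. Let $g$ be the monodromy at $\mathsf c$, with
$gf_{\mathsf c}=\varkappa f_{\mathsf c}$, and let a lifted strip join $\mathsf c$ to
$\mathsf c'$. Then
\[
(\varkappa^{-1}-\varkappa)f^*_{\mathsf c}
=[f_{\mathsf c},f^*_{\mathsf c}]\,
\frac{gf_{\mathsf c'}-\varkappa f_{\mathsf c'}}{[f_{\mathsf c},f_{\mathsf c'}]},\qquad
[f_{\mathsf c},f^*_{\mathsf c}]=\pm2\theta_eD'(e).
\]
Here $gf_{\mathsf c'}$ is again the recessive solution of a cusp, and $\theta_e/t$ has a
nonzero limit. So, up to at most two factors $\theta_e$, each of $\widetilde W$ and $A$
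is a finite sum
\begin{equation}\label{laurent}
\sum_nc_n(\varkappa)\prod_SX_S^{n_S}.
\end{equation}
The $c_n$ are Laurent polynomials, and all the monomials have the same degree. In
particular $\sum_Sn_S$ is the same for all of them.

{\it Step 4. Distinct monomials have distinct exponents.} Let $n\ne0$ be the difference
of two multi-indices in \eqref{laurent}. It has degree zero. We claim that
$\sum n_SI_S$ is a period.

Fix a point $z_e$ near each double pole. Cut off each $\gamma_S$ near its ends and join
it to these points within small punctured discs. Call the result $\gamma'_S$. Then
\[
I_S=\int_{\gamma'_S}\eta+\Phi_e+\Phi_{e'}+(\text{linear function of }\o,m).
\]
Here $\Phi_e$ is a value at $z_e$ of the primitive $\rho\log D+o(1)$ of the branch of
$\eta$ with the recessive residue $\rho$. It does not depend on $S$. The terms $\Phi_e$
cancel in $\sum n_SI_S$, because $n$ has degree zero.

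Lift $\gamma'_S$ to $\Sigma_p$, and let $\Gamma_S$ be this lift minus its image under
the sheet involution. Then $\int_{\Gamma_S}\eta=2\int_{\gamma_S'}\eta$. The boundary of
$\Gamma_S$ is $(z_e^--z_e^+)+(z_{e'}^--z_{e'}^+)$, where $z_e^+$ lies on the sheet with
the recessive residue. So $\Gamma=\sum n_S\Gamma_S$ is a cycle. An arc that crosses $S$
and joins its two critical points lifts to a closed curve on $\Sigma_p$. The
intersection number of this curve with $\Gamma$ is $\pm2n_S$. Hence $\Gamma$ is not
homologous to zero, and the claim follows.

{\it Step 5. The radial function.} The zeros of $\D$ are real. So each $\varkappa_e$ is
a constant times $e^{t\ell}$, where $\ell$ is a real linear form in $(\o,m)$. In each
$c_n$, collect the terms with equal forms. This is an exact operation. By \eqref{XS},
$\widetilde W(tp)$ then has an expansion near $p_0\in\C^3$, in which the differences of
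exponents are periods or nonzero real linear forms. The sum is not empty, because
$W\ne0$ at $\l=0$, $\o=it$ for large $t$.

Now restrict to $m=\mu$. If two exponents differ by a constant, this constant is real
and nonzero, and we absorb the smaller term in the error. For $\o\notin\cL$, Stirling's
formula gives
\[
F_t=t^{N}(b+o(1))e^{tZ(\o)}\,\widetilde W(t\o,t\l,t\mu),
\]
where $b\ne0$ and $\Re Z$ is bounded on bounded subsets of $\C\setminus\cL$. This
proves i).

{\it Step 6. The angular function.} Let $a\ne0$. The numbers
$\varkappa_{\pm1}=e^{i\pi(s\pm m)}$ are constant along the progression. At
$e=\pm i/\sqrt\alpha$, the number $\varkappa_e$ is a constant times $e^{\pm t\ell}$,
where $\ell$ is a real multiple of $H(i/\sqrt\alpha)$. Thus $\Re\ell\ne0$ for
$\o\notin\cL$. So each $c_n$ either vanishes identically or is asymptotic to a single
exponential. They do not all vanish, by Proposition \ref{P-cone} iv). This proves ii)
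for $a\ne0$.

For $a=0$ the angular equation is hypergeometric. Gauss's formula gives, for $|m|>|s|$,
\[
A=\pm2^{2|m|+1}\,\frac{\Gamma(1+|m+s|)\,\Gamma(1+|m-s|)}{\Gamma(|m|-l)\,\Gamma(|m|+l+1)},
\qquad l(l+1)=\l^2+s^2-2\kappa .
\]
The assertion follows from Stirling's formula and the reflection formula.

{\it Step 7. The limits.} By i) and ii), $u_t$ and $v_t$ converge almost everywhere. By
Lemma \ref{L-up} and (P1), they converge in $L^1_{loc}$. In the same way
$t^{-1}\log|\widetilde W(tp)|$ converges in $L^1_{loc}(\C^3)$ to a psh function $h$.
Near regular points, $h$ is the maximum of the real parts of the exponents.

The function $h$ is positively homogeneous of degree one, and $h\le C|p|$. Its
restriction to a complex line through $0$ is either $-\infty$ or a positively
homogeneous subharmonic function, which is convex. So $h(p)\ge-h(-p)\ge-C|p|$ almost
everywhere, and then everywhere by upper semicontinuity. Finally
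$u=h(\cdot,\cdot,\mu)+\Re Z$ almost everywhere. Hence $u$ is locally bounded. \BBox

\begin{proposition}\label{P-lower}
Over $\C\setminus\cL$, every weak limit $\gn$ of the measures $dd^cu_t\wedge dd^cv_t$
satisfies $\gn\ge dd^cu\wedge dd^cv$.
\end{proposition}

\noindent{\bf Proof.} Consider the expansions of Proposition \ref{P-exp}. By
\eqref{dl}, all differences of exponents have nonzero differentials. The wedge product
of a radial and an angular differential is not identically zero. If the radial
difference depends only on $\o$, this follows from $\partial_\l(Y_j-Y_{j'})\ne0$.
Otherwise it is Lemma \ref{L-ind}. So Lemma \ref{L-trans} gives
$\gn=dd^cu\wedge dd^cv$ on an open set whose complement over $\C\setminus\cL$ is covered
by countably many local analytic curves. By Lemma \ref{L-mass}, it remains to show that
$T=dd^cv$ has no mass on such curves.

Near a point where $A_t$ has an expansion, $v$ is continuous and its Lelong numbers
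vanish. So (P3) applies. The remaining points lie on an algebraic curve. Let $Z$ be one
of its irreducible components. By Proposition \ref{P-cone} i),
\[
\supp T\subset\{|\Im\l|\le c_1|\Im\o|\}.
\]
Hence a line $\o=\mathrm{const}$ is not contained in $\supp T$ and carries no mass. Any
other component $Z$ contains a point $(\o_0,\l_0)$ with $\o_0$ real.

A subsequence of $v_t(\o_0,\cdot)$ converges in $L^1_{loc}(\C)$ to a subharmonic
function $v^0\le v(\o_0,\cdot)$. It is not identically $-\infty$, because $v_t\to v$
uniformly near $(\o_0,i)$. By \eqref{weyl}, the Riesz measure of $v^0$ has no atoms. So
the Lelong number of $v(\o_0,\cdot)$ at $\l_0$ is zero, and so is that of $v$ at
$(\o_0,\l_0)$. By (P3), $T$ has no mass on $Z$. \BBox

\section{The counting function}\label{s-count}

Let $t\to\infty$ and $m/t\to\mu\in\R$; for the moment $t$ need not equal $|m|$. By
Lemma \ref{L-up}, Proposition \ref{P-cone} iv) and (P1), we may pass to a subsequence on
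which $u_t\to u$ and $v_t\to v$ in $L^1_{loc}$. Put
\[
T_t=dd^cv_t,\qquad T=dd^cv,\qquad \gn_t=dd^cu_t\wedge T_t .
\]
The measure $t^2\gn_t$ counts the rescaled resonances with the given $m$. Each is
counted twice, because we use $\l$ in place of $\l^2$.

Fix a disc $B$ in the $\o$-plane, centred at $0$. The closed cone $\cZ_F$ does not
contain $(0,\pm1,0)$, by Proposition \ref{P-cone} iii). Using this and Theorem
\ref{T2} i), choose $L$ so large that the following holds over a neighbourhood of
$\overline B$. For large $t$, the measure $\gn_t$ is supported in $|\l|<L$. Moreover,
$\cZ_F$ and $\cZ_A$ have no common point $(\o,\l,\mu)$ with $|\l|\ge L$. By Proposition
\ref{P-cone} they have no common point with $\Im\o>0$ either.

Take a smooth function $\chi(\l)\ge0$ with compact support that equals $1$ for
$|\l|\le L$. Where $F_t$ has no zeros, $u_t$ is pluriharmonic. Hence
\begin{equation}\label{unif}
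u_tT_t\to uT\quad\text{on }\{|\l|\ge L\}\cup\{\Im\o>0\},
\end{equation}
because near $\supp T$ in this region $u_t\to u$ locally uniformly and $u$ is
pluriharmonic. Subtracting a constant, we may assume that $u_t\le0$ on
$\overline B\times\supp\chi$. Put
\[
V_t=\pi_*(\chi u_tT_t),\quad\text{that is,}\quad
V_t(\o)=\frac1t\sum_{A_t(\o,\l)=0}\chi(\l)\,u_t(\o,\l)\le0 .
\]
For smooth $\phi(\o)$ supported in $\overline B$ we have
\begin{equation}\label{jensen}
\int\phi\,d\gn_t=\int u_tT_t\wedge dd^c(\chi\phi)=\int V_t\,dd^c\phi+E_t(\phi).
\end{equation}
Here $E_t(\phi)$ collects the terms in which $\chi$ is differentiated. By \eqref{unif},
it converges to the same expression $E(\phi)$ with $uT$ in place of $u_tT_t$.

Let $B_0$ be a small closed disc in $B\cap\{\Im\o>0\}$. Choose a smooth $\phi\ge0$ that
is positive exactly on $B$ and strictly subharmonic in $B\setminus B_0$. For example,
outside $B_0$ take $\phi=e^{-1/g}$, where $g$ is a small multiple of the Green function
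of $B$ with pole at the centre of $B_0$. Then \eqref{jensen} and \eqref{unif} give
\begin{equation}\label{bound}
\int\phi\,d\gn_t+\int_{B\setminus B_0}|V_t|\,dd^c\phi
=\int_{B_0}V_t\,dd^c\phi+E_t(\phi)=O(1).
\end{equation}

\noindent{\bf Proof of Theorem \ref{T2} ii).} By part i), only $|m|\le C(1+R)$
contribute, and each $\cN_m(R)$ is finite. If the bound fails, there is a sequence
$t=R\to\infty$ with $m/t\to\mu$ and $\cN_m(R)/R^2\to\infty$. This contradicts
\eqref{bound} for a large disc $B$. \BBox

\noindent{\bf Proof of Theorem \ref{T3}, except for \eqref{C0}.} Now let $t=|m|$ run
through one progression. The limits $u,v$ exist by Proposition \ref{P-exp}. By
\eqref{bound} and \eqref{unif}, every subsequence has a further subsequence on which
$\gn_t\to\gn$ and $V_t\to V$ as measures over $B$. Define the defect
\[
\delta=\pi_*(\chi uT)-V .
\]
It has three properties.

1) $\delta\ge0$. Indeed, by (P1) every limit of $V_t$ is at most
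$\pi_*(\chi\tilde uT)$ for each continuous $\tilde u>u$. Let $\tilde u$ decrease to $u$.

2) $\delta=0$ on $B\cap\{\Im\o>0\}$, by \eqref{unif}.

3) $dd^c\delta=\pi_*(dd^cu\wedge T)-\pi_*\gn$. Indeed, the measure $dd^cu\wedge T$ is
supported in $|\l|<L$ over $B$, and so it satisfies \eqref{jensen} with $uT$ and $E$.
Subtract the limit of \eqref{jensen}.

By 3), $dd^c\delta$ is a measure, so $\delta$ is a locally integrable function. By 3)
and Proposition \ref{P-lower}, $\delta$ is superharmonic on $B\setminus\cL$. The set
$\cL$ consists of vertical lines, so each component of $B\setminus\cL$ meets
$\{\Im\o>0\}$. By 1), 2) and the minimum principle, $\delta=0$ almost everywhere in $B$.

Now 3) gives $\pi_*\gn=\pi_*(dd^cu\wedge T)$ on all of $B$. This limit does not depend
on the subsequence, and $B$ is arbitrary. \BBox

\section{The lower bound and the Weyl law}\label{s-low}

\begin{proposition}\label{P-pos}
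If $\mu_j=1$, then $\gm_j$ has positive mass near every sufficiently large real $\o_0$.
\end{proposition}

\noindent{\bf Proof.} Let $t=m$ and $\mu=1$. Take $\o_0$ so large that $K>0$ on
$[r_-,r_+]$. For real $\o$ near $\o_0$ put
\[
\l_*(\o)=\min_{r_-<r<r_+}K/\sqrt\D,\qquad \l_0=\l_*(\o_0).
\]
By \eqref{two}, at $(\o_0,\l_0)$ the radial polynomial $P$ has one double zero $r_1$ and
is negative elsewhere on $[r_-,r_+]$. So $\l_*$ extends holomorphically near $\o_0$, and
$\l_*'\ge c_2>c_1$ on the real axis. For large $\o_0$ we also have $\l_0>|q(0)|$.

{\it Step 1. Zero curves of $W$.} At $(\o_0,\l_0)$ write $\eta=-i(r-r_1)w(r)\,dr$ with
$w>0$. On a large compact part of $(r_-,r_+)$ consider the path
$z=r+i\varepsilon/w(r)$. Along it
\[
\Re\int_{r_1}^z\eta=\varepsilon(r-r_1)+O(\varepsilon^2)\quad\text{in }C^1,
\]
so this function increases when $\varepsilon$ is small. In the coordinate $\int\eta$,
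the cusps at $r_\pm$ contain half-planes bounded by horizontal lines. We continue the
path into them along slanted rays. The result is a progressive path $\gamma$ passing
above $r_1$, with recessive solutions $\psi^+_{r_-}$ and $\psi^+_{r_+}$. The conjugate
path $\bar\gamma$ is progressive, with recessive solutions $\psi^-_{r_-}$ and
$\psi^-_{r_+}$.

Put $W^\sharp=[\psi^+_{r_-},\psi^-_{r_+}]$. The Pl\"ucker identity gives
\[
WW^\sharp=[\psi^-_{r_-},\psi^-_{r_+}]\,[\psi^+_{r_-},\psi^+_{r_+}]
\pm4\theta_{r_-}\theta_{r_+}\D'(r_-)\D'(r_+).
\]
By Lemma \ref{L-wkb}, near $(\o_0,\l_0)$ and in the rescaled variables,
\[
WW^\sharp=f_t\,(1+e^{tS_t}),\qquad S_t\to S=I_\gamma+I_{\bar\gamma}.
\]
Here $S_t$ and $f_t$ are holomorphic, and $f_t$ has no zeros. The regularizations at the
ends cancel in $S$. So $S$ is the integral of $\eta$ around the two zeros of $P$ near
$r_1$. It is real at real points and vanishes on the curve $\l=\l_*(\o)$. By the residue
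theorem $\partial_\l S\ne0$ at $(\o_0,\l_0)$, and hence also $\partial_\o S\ne0$ there.

Therefore $WW^\sharp$ vanishes on the curves
\[
S_t=iy,\qquad y\in\pi(2\Z+1)/t .
\]
For small $|y|$ and large $t$, these are graphs over a fixed small disc $B_1$ centred at
$\o_0$. On each of them, $W$ or $W^\sharp$ vanishes identically.

Fix a small $\varepsilon>0$. For $\varepsilon/2\le|y|\le\varepsilon$ and the appropriate
sign of $y$, the curve contains a point with $\l=\l_0$ and $\Im\o\le-c\varepsilon$. At
such points $W^\sharp\ne0$ for large $t$, by Lemma \ref{L-mono} a): the exponents of
both its solutions have $\Re\rho>0$, and $P\notin(-\infty,0]$ on $(r_-,r_+)$. So at
least $c\varepsilon t$ of these curves are zero curves of $W$, and hence of $F_t$.

{\it Step 2. Zeros of $A_t$ on these curves.} We have $|\partial_\o q|\le c_1<\l_*'$. So
both $\l_*-q$ and $\l_*+q$ increase with $\o$. Hence the integral in \eqref{weyl}, taken
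at $\l=\l_*(\o)$, is strictly increasing near $\o_0$. The angular eigenvalues are simple
and continuous in $\o$. Therefore $A_t(\o,\l_*(\o))$ has at least $ct$ real zeros in
$\frac12B_1$.

If $B_1$ is small, then $|\Im\l_*(\o)|>c_1|\Im\o|$ for nonreal $\o\in B_1$. So
$v_t\to v$ uniformly near the corresponding points $(\o,\l_*(\o))$. Consider any
sequence of graphs over $B_1$ that converges to the graph of $\l_*$. By (P1), the
restrictions of $v_t$ to them converge in $L^1_{loc}(B_1)$, always to the same limit.
The constant sequence shows that this limit is not harmonic.

It follows that for small $\varepsilon$ and large $t$, the function $A_t$ has at least
$ct$ zeros on every curve $S_t=iy$ with $|y|\le\varepsilon$. Otherwise some sequence
with $y\to0$ would have $o(t)$ zeros, and the limit would be harmonic. Together with
Step 1, this gives at least $ct^2$ resonances over $B_1$. \BBox

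\noindent{\bf Proof of Theorem \ref{T1} and of \eqref{C0}.} Let $f$ be a continuous
function on $\C$ with compact support. Write
\[
R^{-3}\sum f(\sigma/R)=R^{-1}\sum_mf_{m,R},
\]
where $f_{m,R}$ is $R^{-2}$ times the sum over the resonances with the given $m$. By
Theorem \ref{T2}, the numbers $f_{m,R}$ are uniformly bounded, and they vanish for
$|m|>CR$. If $|m|/R\to y>0$ along the $j$-th progression, then Theorem \ref{T3} gives
\[
f_{m,R}\to y^2\int f\big(y(\o-\Omega\mu_j)\big)\,d\gm_j(\o).
\]
Each progression has step $2$. By dominated convergence,
\[
R^{-3}\sum f(\sigma/R)\to\int f\,d\gM:=\frac12\sum_{j=1}^4\int_0^\infty y^2
\int f\big(y(\o-\Omega\mu_j)\big)\,d\gm_j(\o)\,dy .
\]
The measure $\gM$ is locally finite and homogeneous of degree $3$, so it does not charge
circles centred at $0$. It is supported in $\{\Im\sigma\le0\}$, by Proposition
\ref{P-cone}. Hence $\cN(R)/R^3$ tends to $C_0=\gM(\{|\sigma|\le1\})<\infty$.
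Integrating in $y$ gives \eqref{C0}. Finally, $C_0>0$ by Proposition \ref{P-pos}. \BBox

\section{Appendix. Independence of the periods}

\begin{lemma}\label{L-ind}
Let $Z$ be a radial period. Let $Y$ be an angular period if $a\ne0$, and let $Y=\l$ if
$a=0$. Then $J=Z_\o Y_\l-Z_\l Y_\o$ does not vanish identically on any open part of the
plane $m=\pm1$.
\end{lemma}

\noindent{\bf Proof.} Suppose that it does. By homogeneity, $J\equiv0$ on an open subset
of $\C^3$. Continue $Z$ and $Y$ to a point with $m=0$, $\l\ne0$ and small
$\varsigma=\o^2/\l^2$. This is possible because the quartics involved degenerate only on
an algebraic hypersurface, which contains no such point.

On the plane $m=0$, Euler's identity gives $ZY_\l-YZ_\l=\o J=0$. So $Z/Y$ is independent
of $\l$ and homogeneous of degree zero, and hence constant. By \eqref{dl}, a nonzero
integral
\[
\varpi(\varsigma)=\oint\frac{dr}{\sqrt{\D(r)-\varsigma(r^2+a^2)^2}}
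\]
is then a constant multiple of $Y_\l$.

Let $a=0$. Then $\varpi$ is constant. But all such integrals tend to zero as
$\varsigma\to+\infty$. To see this, substitute $r=\varsigma^{-1/4}w$ if $Q\ne0$, and
$r=\varsigma^{-1/3}w$ if $Q=0$. This is a contradiction.

Let $a\ne0$. We have
\[
\Theta-\varsigma a^2(1-x^2)^2=(1-x^2)\big(1-k^2(1-x^2)\big),\qquad
k^2=\frac{\alpha}{1+\alpha}+a^2\varsigma .
\]
So $Y_\l$ is a nonzero solution of Legendre's equation for the complete elliptic
integrals with modulus $k$. This equation has irreducible monodromy. Hence the
continuations of $\varpi$ span its whole two-dimensional space of solutions. They are
all radial integrals of the form above, so \emph{every} such integral solves Legendre's
equation.

The only finite singular points of that equation are $k^2=0$ and $k^2=1$, that is, one
negative value of $\varsigma$ and $\varsigma=c_1^{-2}$. Since $0<c_2^{-2}<c_1^{-2}$, all
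radial integrals stay bounded as $\varsigma\to c_2^{-2}$. However, at
$\varsigma=c_2^{-2}$ the polynomial $\D-\varsigma(r^2+a^2)^2$ has a multiple zero. The
area of the period parallelogram is
\[
2\int_\C\frac{d\Re r\,d\Im r}{|\D(r)-\varsigma(r^2+a^2)^2|},
\]
and by Fatou's lemma it tends to infinity. This is a contradiction. \BBox

\end{document}
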